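\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bb}{\mathbf{b}}

\title{Counting dominant maps to orbifold pairs of general type}
\author{Claude}
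\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in characteristic zero, the number of dominant maps from a variety $X$ to a fixed orbifold pair of general type is at most exponential in the negative Euler characteristic of a curve section of $X$. We also prove a finiteness theorem for pointed maps which need not be dominant, and a stronger bound for one-dimensional targets.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{BJ} Bartsch and Javanpeykar extended the finiteness theorems of Kobayashi--Ochiai \cite{KO} and Tsushima \cite{Tsu} to Campana's orbifold pairs \cite{Cam}: a normal variety has only finitely many separably dominant maps to a smooth proper orbifold of general type. In this paper we bound the number of these maps in characteristic zero. In every dimension, the bound depends on the source only through one curve.

Let $k$ be an algebraically closed field of characteristic zero. A \emph{smooth proper orbifold} $(Y,\Delta)$ consists of a smooth proper variety $Y$ and a divisor $\Delta=\sum_i(1-\frac1{m_i})\Delta_i$ with strict normal crossings support, where $m_i\in\{2,3,\dots,\infty\}$. It is of \emph{general type} if $K_Y+\Delta$ is big. For $X$ normal, an \emph{orbifold near-map} $f\colon X\dashrightarrow(Y,\Delta)$ is a rational map, with image not contained in $\supp\Delta$, such that every component of $f^*\Delta_i$ has coefficient at least $m_i$. If it is defined everywhere, it is an \emph{orbifold morphism}.

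Let $X\subseteq\PP^\ell$ be a normal quasi-projective variety of positive dimension. Its intersection with a general linear space of codimension $\dim X-1$ is a smooth connected curve, say of genus $g(X)$ with $s(X)$ punctures. We put
\[\chi(X):=2g(X)-2+s(X).\]

\begin{theorem}\label{thm1}
Let $(Y,\Delta)$ be a smooth proper orbifold of general type with $\dim Y\geq1$. There is a constant $c=c(Y,\Delta)$ such that every normal quasi-projective variety $X\subseteq\PP^\ell$ of positive dimension has at most $c^{\chi(X)}$ dominant orbifold near-maps to $(Y,\Delta)$.
\end{theorem}

Linear sections can be replaced by other families of curves; see Theorem \ref{thm:final}. An orbifold source $(X,\Delta_X)$ is covered by applying the theorem to $X\setminus\supp\Delta_X$.

Effective bounds for orbifold pairs were predicted in \cite{BJ}. Finiteness with varying target has since been proved in \cite{BJR26}. For $\Delta=0$ and $X$ projective, effective bounds under various additional hypotheses are given in \cite{BD,Heier,NP}. In these bounds the exponent is governed by the volume or by a Betti number of $X$, and $\chi(X)$ is often much smaller. Consider the following $n$-dimensional sources, where $n=\dim Y$; the last line uses Theorem \ref{thm:final}.
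\begin{center}
\begin{tabular}{l|c|c}
source & (log) volume & our exponent\\ \hline
$\PP^n$ minus a smooth divisor of degree $d\gg0$ & $(d-n-1)^n$ & $d-2$\\
smooth hypersurface of degree $d\gg0$ & $d(d-n-2)^n$ & $d(d-3)$\\
product of $n$ curves of genus $g\geq2$ & $n!\,(2g-2)^n$ & $2g-2$
\end{tabular}
\end{center}
For $n\geq2$, the number of maps is thus subexponential in the volume in each case.

For curves, $\chi(X)$ is the volume. Here Evertse \cite{Eve} bounded the number of maps to $\PP^1\setminus\{0,1,\infty\}$ by $2\cdot7^{2s(X)}$, and Tanabe \cite{Tan} bounded the number of maps between compact curves by $(cg)^{2g}$; see also \cite{Tan26}. For every orbifold curve of general type, we obtain a subexponential bound when the genus of the source is small compared with the number of punctures.

\begin{theorem}\label{thm2}
In Theorem \ref{thm1}, suppose that $\dim Y=1$, and let $6/7<\alpha<1$. Write $g=g(X)$ and $\chi=\chi(X)$, and assume $\chi\geq1$. Then the number of dominant orbifold near-maps is at most
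\[\exp\bigl(c\,(g+1)^{1-\alpha}\chi^{\alpha}\log(2\chi)\bigr),\qquad c=c(Y,\Delta,\alpha).\]
\end{theorem}

Together, the two theorems show that for a growing boundary divisor on a fixed variety, the number of dominant maps to \emph{any} orbifold of general type is subexponential in the volume (Corollary \ref{cor:volume}). One would like a bound which is polynomial in $\chi(X)$. Already for compact curves this is a well-known problem (see \cite{NP}), and we do not solve it. Unlike \cite{BJ}, we say nothing about positive characteristic.

The geometric input to Theorem \ref{thm1} is a rigidity statement which also allows us to replace dominance by a condition at one point.

\begin{theorem}\label{thm3}
Let $(Y,\Delta)$ be a smooth proper orbifold of general type, let $K\supseteq k$ be algebraically closed, and let $y\in Y(K)$ lie over the generic point of $Y$. For every smooth variety $X$ over $K$ and every $P\in X(K)$, there are only finitely many orbifold morphisms $f\colon X\to(Y,\Delta)_K$ with $f(P)=y$.
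\end{theorem}

For a complex orbifold, this applies to a very general point $y$, for all $(X,P)$ at once. When $\Delta=0$ it follows from Mori's bend-and-break \cite{Mori}. Bend-and-break is combined with \cite{BJ} in \cite[\S4]{BJR23} to show that certain spaces of orbifold maps have dimension at most one. See \cite{JLSZ} for pointed maps to moduli spaces.

Like Kobayashi--Ochiai and Tsushima, we study a map through the pluricanonical forms it pulls back. Applying B\'ezout's theorem directly to these forms would put a plurigenus of $X$ in the exponent. We therefore restrict to curves, where the number of unknowns is only $O(\chi)$. The difficulty is that the restricted maps are no longer dominant and may deform. We show that they move in at most $\dim Y$ parameters (Proposition \ref{prop:rigid}), using derivations of the base field in place of an orbifold bend-and-break. It follows that all dominant maps satisfy a system of differential equations of bounded order, whose solutions we then count.

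Counting by jets and B\'ezout's theorem goes back to Buium \cite{Bui} and Hrushovski--Pillay \cite{HP}; similar arguments occur in coding theory \cite{Kop,Jer}. For Theorem \ref{thm2} we construct the differential equation by the ``hidden derivative'' interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. Their method handles prescribed values at known points. We extend it to the orbifold conditions, which are tangency conditions at unknown points.

\subsection{Conventions}
A \emph{variety} is an integral separated scheme of finite type over an algebraically closed field, which is $k$ unless stated otherwise. We fix a smooth proper orbifold $(Y,\Delta)$ of general type and dimension $n\geq1$. The letter $c$ denotes positive constants which depend only on $(Y,\Delta)$, and on $\theta$ or $\alpha$ where these occur; its value may change from line to line. Given a derivation $\partial$ and a polynomial $Q$ in $T_0,\dots,T_r$, we write $Q[y]=Q(y,\partial y,\dots,\partial^ry)$.

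We use \emph{B\'ezout's inequality} in the following standard forms \cite{Heintz,HS}. If $Z\subseteq\bA^u$ is cut out by polynomials of degree at most $d$, where $d\geq1$, then the degrees of its irreducible components add up to at most $d^u$. If $Z_1\subseteq\bA^u$ is irreducible and a rational map $Z_1\dashrightarrow\bA^{u'}$ has numerators and a common denominator of degree at most $d$, then its image is dense or lies in a hypersurface of degree at most $d^u\deg Z_1$.

\section{Pluricanonical forms and derivations}

In this section we evaluate pluricanonical forms on arbitrary derivations. This makes the usual pullback of orbifold differentials (cf.\ \cite[\S4]{BJ}) available for maps from curves over large fields.

By Chow's lemma there is a birational morphism $\mu\colon\widetilde Y\to Y$ with $\widetilde Y\subseteq\PP^M$ closed and contained in no hyperplane. Let $y_0=1,y_1,\dots,y_M\in k(Y)$ be the affine coordinates, numbered so that $y_1,\dots,y_n$ are algebraically independent. Since $K_Y+\Delta$ is big, Kodaira's lemma gives an integer $N\geq1$, with $N\Delta$ integral, and nonzero sections $\sigma_0,\dots,\sigma_M$ of $N(K_Y+\Delta)$ with $\sigma_j=y_j\sigma_0$. Write
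\[\sigma_0=\frac{a(y_1,\dots,y_M)}{b(y_1,\dots,y_M)}\,(dy_1\wedge\dots\wedge dy_n)^{\otimes N}\]
with $a$ and $b$ polynomials. We fix these data, and equations for $\widetilde Y$.

\begin{definition}
Let $L\supseteq k$ be a field. A point $f\in Y(L)$ is \emph{generic} if it lies over the generic point of $Y$; we then put $f_j=y_j(f)$. Let $v$ be a normalized discrete valuation of $L$, trivial on $k$, so that $f$ extends to its valuation ring $\cO_v$. We say that $f$ is \emph{orbifold at $v$} if, for every $i$, the pullback of a local equation of $\Delta_i$ has valuation zero or at least $m_i$.
\end{definition}

For a generic $f\in Y(L)$ and $k$-derivations $\delta_1,\dots,\delta_n$ of $L$, the value of $f^*\sigma_j$ on $(\delta_1\wedge\dots\wedge\delta_n)^{\otimes N}$ is
\begin{equation}\label{eq:Phi}
\Phi_j(f;\delta_1,\dots,\delta_n)=f_j\,\frac{a(f)}{b(f)}\,\det(\delta_if_l)_{1\leq i,l\leq n}^{N}.
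\end{equation}

\begin{lemma}\label{lem:val}
Suppose that every $\delta_i$ preserves $\cO_v$. Then $v(\Phi_j)\geq-N$. If $f$ is orbifold at $v$, or if all the $\delta_i$ kill a common uniformizer, then $v(\Phi_j)\geq0$.
\end{lemma}
\begin{proof}
At a closed point in the closure of the centre of $v$ on $Y$, choose local parameters $z_1,\dots,z_n$ such that locally $\Delta=\sum_l\nu_l\{z_l=0\}$ with $0\leq\nu_l\leq1$. Then $\sigma_j$ is a regular multiple of
\[\prod_lz_l^{N(1-\nu_l)}\Bigl(\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}\Bigr)^{\otimes N}.\]
Write $z_l(f)=\pi^{t_l}u_l$, with $\pi$ a uniformizer and $u_l$ a unit. The matrix of logarithmic derivatives has entries $t_l\,\delta_i\pi/\pi+\delta_iu_l/u_l$. It is the sum of an integral matrix and a matrix of rank at most one with at most a simple pole. Hence its determinant has at most a simple pole, and
\[v(\Phi_j)\geq N\Bigl(\sum_l(1-\nu_l)t_l-1\Bigr).\]
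The determinant is integral if all $\delta_i\pi$ vanish or all $t_l$ vanish. Finally, if $f$ is orbifold at $v$ and $t_l>0$, then $(1-\nu_l)t_l\geq1$.
\end{proof}

\begin{definition}
Let $K\supseteq k$ be algebraically closed, let $C$ be a smooth projective connected curve of genus $g$ over $K$, and let $S\subset C(K)$ be finite. We put $\chi(C,S)=2g-2+|S|$. We let $\cM(C,S)$ be the set of generic points $f\in Y(K(C))$ which are orbifold at all closed points of $C\setminus S$.
\end{definition}

Genericity always refers to $k$. An element of $\cM(C,S)$ defines a morphism $C\to\widetilde Y_K$, which of course need not be dominant.

\begin{remark}\label{rem:restrict}
Let $f\colon X\to(Y,\Delta)$ be an orbifold morphism with $X$ smooth. A local equation of $f^*\Delta_i$ is a unit times a product of prime elements, each with exponent at least $m_i$. Hence the composition of $f$ with any morphism $C\setminus S\to X$ lies in $\cM(C,S)$, provided that it is generic.
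\end{remark}

\begin{lemma}\label{lem:degree}
Let $f\in\cM(C,S)$ and $x\in K(C)\setminus K$.
\begin{enumerate}[label=(\alph*)]
\item If $\delta_2,\dots,\delta_n$ are $k$-derivations of $K(C)$ preserving $K$, then
\[\Phi_j(f;d/dx,\delta_2,\dots,\delta_n)\,(dx)^{\otimes N}\in H^0(C,\omega_C(S)^{\otimes N}).\]
\item If $f$ is nonconstant, then $\deg f^*\cO_{\PP^M}(1)\leq N\chi(C,S)$. In particular, $\chi(C,S)\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The form in (a) is unchanged if we replace $x$, or add multiples of $d/dx$ to the $\delta_i$. At a given point $P$ we may therefore assume that $x$ is a uniformizer and that $\delta_ix=0$. The derivations then preserve $K[x]$, and hence $\cO_{C,P}$, which is essentially \'etale over $K[x]$. Now apply Lemma \ref{lem:val}.

For (b), adjoin $x$ to a transcendence basis of $K/k$ and consider the corresponding partial derivatives $\delta$. They preserve $K$. As $f_1,\dots,f_n$ are algebraically independent over $k$, the vectors $(\delta f_1,\dots,\delta f_n)$ span $K(C)^n$. The vector for $\delta=d/dx$ is nonzero because $f$ is nonconstant. So we can choose $\delta_2,\dots,\delta_n$ with $\Phi_0\neq0$. Then $f=(\Phi_0:\dots:\Phi_M)$, and (b) follows from (a).
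\end{proof}

\section{Pointed maps from curves}

In this section we prove that a map through a generic point is rigid, and we deduce that the elements of $\cM(C,S)$ satisfy a differential equation of order $n$.

\begin{proposition}\label{prop:rigid}
Let $(C,S)$ be defined over $K$, let $P\in C(K)\setminus S$, and let $K'\supseteq K$ be algebraically closed. If $f\in\cM(C_{K'},S)$ and $f(P)$ is a generic point of $Y(K)$, then $f$ is defined over $K$.
\end{proposition}
\begin{proof}
The map $f$ is defined over a finitely generated extension $F$ of $K$. Let $t\in K(C)$ be a uniformizer at $P$. Since $f(P)$ is generic, the $f_j$ are regular at $P$, so $f_j=\sum_{l\geq0}f_{jl}t^l$ with $f_{jl}\in F$ and $f_{j0}\in K$. The fields $F$ and $K((t))$ are linearly disjoint over $K$, so it suffices to show that every $f_{jl}$ lies in $K$.

Suppose not. Then some $f_{jl}$ has a pole along a prime divisor $T_0$ on a smooth $K$-variety $T$ with function field $F$. After shrinking $T$, there are \'etale coordinates $\pi_1,\dots,\pi_e$ on $T$ with $T_0=\{\pi_1=0\}$. Let $R$ be the local ring of $C\times_KT$ at the generic point of $\{P\}\times T_0$. It is regular, with maximal ideal $(t,\pi_1)$, and essentially \'etale over $K[t,\pi_1,\dots,\pi_e]$. Expansion in $t$ embeds $R$ in $\cO_{T,T_0}[[t]]$.

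The elements $f_{10},\dots,f_{n0}$ of $K$ are algebraically independent over $k$. Choose $k$-derivations $\delta_1,\dots,\delta_n$ of $K$ such that $(\delta_if_{l0})$ is the identity matrix. Extend them to $R$ by letting them kill $t,\pi_1,\dots,\pi_e$, and put $\Phi_j=\Phi_j(f;\delta_1,\dots,\delta_n)$.

A height one prime of $R$ is either $(\pi_1)$, or it comes from a divisor dominating $T$. In the first case the $\delta_i$ kill a uniformizer. In the second case the prime is a closed point of $C_F$. This point is not in $S$, because $S\times T$ is disjoint from $\{P\}\times T$, so $f$ is orbifold there. By Lemma \ref{lem:val} and the normality of $R$, all the $\Phi_j$ lie in $R$.

The $\delta_i$ act coefficientwise on power series in $t$. By \eqref{eq:Phi}, the constant term of $\Phi_0$ is therefore $a(f(P))/b(f(P))\in K^\times$. Thus $\Phi_0$ is a unit of $R$, and $f_j=\Phi_j/\Phi_0\in R$. So no $f_{jl}$ has a pole along $T_0$, a contradiction.
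\end{proof}

Next, we parametrize $\cM(C,S)$ using few variables and equations of bounded degree.

\begin{lemma}\label{lem:param}
Suppose that $\chi=\chi(C,S)\geq1$. There are a line bundle $\cL$ on $C$, an integer $u\leq c\chi$, linear maps $p_j,p'_j\colon K^u\to H^0(C,\cL)$ for $0\leq j\leq M$, a closed subset $Z\subseteq\bA^u_K$ cut out in degree at most $c$, and an open subset $Z^\circ\subseteq Z$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $K'\supseteq K$ algebraically closed and $z\in Z^\circ(K')$, the tuples $p(z)$ and $p'(z)$ are proportional and have no common zero, and $p(z)\neq0$. They define a morphism $f_z\colon C_{K'}\to\widetilde Y_{K'}$. If $f_z$ is generic, then $f_z\in\cM(C_{K'},S)$.
\item Every element of $\cM(C,S)$ equals $f_z$ for some $z\in Z^\circ(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose finitely many forms $h_\lambda$ and $e_{\lambda i}$, all of the same degree $d$, such that the opens $\{h_\lambda\neq0\}$ cover $\widetilde Y$ and $e_{\lambda i}/h_\lambda$ is an equation of $\mu^*\Delta_i$ on $\{h_\lambda\neq0\}$. Let $\cL$ have degree $N\chi+2g$.

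Given $p\in H^0(\cL)^{M+1}$ and indices $\lambda,i$, write $h=h_\lambda(p)$, $e=e_{\lambda i}(p)$, $m=m_i$ and
\[w=h\,\mathrm{d}e-e\,\mathrm{d}h\in H^0(\omega_C\otimes\cL^{2d}).\]
Introduce an unknown section $q=q_{\lambda i}$ and the equation
\begin{equation}\label{eq:orb}
\begin{aligned}
w^m&=q\,e^{m-1},& q&\in H^0(\omega_C(S)^{m}\otimes\cL^{d(m+1)}),&&\text{if }m<\infty,\\
w&=q\,e,& q&\in H^0(\omega_C(S)\otimes\cL^{d}),&&\text{if }m=\infty.
\end{aligned}
\end{equation}
If $e\neq0$, this determines a rational section $q$; let us see where it is regular. We always have $\ord w\geq\ord e+\ord h-1$. So $q$ is regular at the points of $S$, at the zeros of $h$, and away from the zeros of $e$. At any other point, $t=\ord e$ is positive and $\ord w=t-1$. There $q$ is regular if and only if $t\geq m$.

Let $Z$ consist of two such tuples $(p,q)$ and $(p',q')$, each satisfying \eqref{eq:orb} and the equations of $\widetilde Y$, with $p_jp'_l=p_lp'_j$ for all $j,l$. There are at most $c\chi$ unknowns, and the equations have bounded degree. Let $Z^\circ$ be the open subset where $p\neq0$ and $p,p'$ have no common zero. At every point of $C$, some $h_\lambda(p)$ or $h_\lambda(p')$ is then nonzero, and the computation above gives (a).

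For $f\in\cM(C,S)$, the bundle $\cL\otimes f^*\cO(-1)$ has degree at least $2g$ by Lemma \ref{lem:degree}. Hence it is generated by two nonzero sections. Multiplying the homogeneous coordinates of $f$ by these sections gives $p$ and $p'$. The computation above shows that the corresponding $q$ and $q'$ are regular, which proves (b).
\end{proof}

\begin{corollary}\label{cor:pointed}
Let $P\in C(K)\setminus S$ and let $y\in Y(K)$ be generic. At most $c^{\max(\chi(C,S),0)}$ elements $f\in\cM(C,S)$ satisfy $f(P)=y$.
\end{corollary}
\begin{proof}
If $\chi(C,S)\leq0$, then $f$ is constant by Lemma \ref{lem:degree}. Otherwise, add to the equations of $Z$ the linear equations saying that the values of $p$ and $p'$ at $P$ are proportional to $y$. By B\'ezout's inequality, the resulting set has at most $c^{\chi(C,S)}$ components. Let $z$ be a geometric generic point of a component meeting $Z^\circ$. Then $f_z(P)=y$, so $f_z$ is generic, and it is defined over $K$ by Proposition \ref{prop:rigid}. Hence this component contributes only one map.
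\end{proof}

\begin{proposition}\label{prop:ode}
Suppose that $\chi=\chi(C,S)\geq1$, and let $\partial=d/dx$ with $x\in K(C)\setminus K$. For each $j$, there is a nonzero $Q\in K(C)[T_0,\dots,T_n]$ of degree at most $c^\chi$ such that $Q[f_j]=0$ for all $f\in\cM(C,S)$.
\end{proposition}
\begin{proof}
Let $\Omega$ be an algebraic closure of $K(C)$, and let $P\in C(\Omega)\setminus S$ be the tautological point. Trivializing $\cL$ generically, we regard the $p_l$ as linear forms in $z$ with coefficients in $K(C)$. The expressions $\partial^l(p_j/p_0)$, for $0\leq l\leq n$, define a rational map
\[\psi\colon\bA^u_\Omega\dashrightarrow\bA^{n+1}_\Omega\]
with denominator $p_0^{n+1}$ and numerators of degree $n+1$. It sends $z$ to the $n$-jet at $P$ of the $j$-th coordinate of $f_z$.

Let $Z_1$ be a component of $Z$ containing a point $z\in Z^\circ(K)$ with $f_z$ generic. Note that $\psi$ is defined at $z$. Let $z'$ be a geometric generic point of $(Z_1)_\Omega$, and put $y=f_{z'}(P)$. A form over $k$ which vanishes at $y$ also vanishes at its specialization $f_z(P)$, and hence on $\widetilde Y$. Thus $y$ is generic, and so is $f_{z'}$.

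By Proposition \ref{prop:rigid}, the map $f_{z'}$ is defined over the algebraic closure of $\Omega(y)$. This field has transcendence degree at most $n$ over $\Omega$, and it contains the $n+1$ coordinates of $\psi(z')$. Therefore $\psi$ is not dominant on $(Z_1)_\Omega$, and its image lies in a hypersurface of degree at most $(n+1)^u\deg Z_1$.

Multiplying the equations of these hypersurfaces over all such $Z_1$ gives a nonzero polynomial over $\Omega$, of degree at most $c^\chi$, which vanishes on the jets of all the $f_j$. These jets lie in $K(C)$. So we may expand the polynomial in a basis of $\Omega/K(C)$ and take any nonzero component.
\end{proof}

\section{Differential equations for maps to orbifold curves}\label{sec:curves}

In this section, which is needed only for Theorem \ref{thm2}, we find an equation of larger order but much smaller degree when $Y=\widetilde Y=\PP^1$. Choose the coordinate $y$ such that $\Delta=\sum_i\nu_i[\beta_i]$ with $\beta_i\in k$, where $\nu_i=1-1/m_i$ and $\sum_i\nu_i>2$.

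Fix $0<\theta<1/6$. Then $\sum_i\min(\nu_i,1-\theta)>2$. Indeed, either all $\nu_i$ are at most $5/6$, or one term exceeds $5/6$ while the others add up to at least $1/2+2/3$. Hence we can fix $\varepsilon>0$ so small that
\begin{equation}\label{eq:gamma}
\gamma_i:=\min(\nu_i,1-\theta)-2\varepsilon>0\qquad\text{and}\qquad\sum_i\gamma_i>2+5\varepsilon.
\end{equation}

For an integer $r\geq1$, put
\[W=r^4,\qquad H=1+\tfrac12+\dots+\tfrac1r,\qquad B=r^3H.\]
We give $T_j$ \emph{weight} $j$. For $\bb\in\mathbb{Z}_{\geq0}^r$, put $|\bb|=\sum_jb_j$, and call $\sum_jjb_j$ its weight. Let $\Lambda(w)$ be the number of $\bb$ of weight at most $w$, and put $\Lambda=\Lambda(W)$. Estimates like the following appear in \cite{Dem} and \cite{BCPZZ}.

\begin{lemma}\label{lem:simplex}
For all $w\geq0$ we have $\Lambda(W-w)\leq3\exp(-w/r^3)\Lambda$. As $r\to\infty$, the sum of $(|\bb|-B)^2$ over all $\bb$ of weight at most $W$ is $o(B^2\Lambda)$.
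\end{lemma}
\begin{proof}
The simplex $\Sigma(w)=\{\xi\in\mathbb{R}^r_{\geq0}:\sum_jj\xi_j\leq w\}$ has volume $w^r/(r!)^2$. The union of the cubes $\bb+[0,1)^r$ with $\bb$ of weight at most $w$ contains $\Sigma(w)$ and is contained in $\Sigma(w+r^2)$. For $w\leq W$ this gives $\Lambda(W-w)/\Lambda\leq(1+(r^2-w)/W)^r$, and the first assertion follows.

Put $W'=W+r^2$. The volume of $\Sigma(W')$ is at most $3\Lambda$. For $\xi$ uniformly distributed in $\Sigma(W')$, the variables $j\xi_j/W'$ have mean $1/(r+1)$, variance at most $1/r^2$, and negative covariances. Thus $\sum_j\xi_j$ has mean $(1+o(1))B$ and variance at most $2(W'/r)^2=o(B^2)$. On the cube of $\bb$ it differs from $|\bb|$ by at most $r=o(B)$. This proves the second assertion.
\end{proof}

We first impose the conditions which do not involve the source. Here $z$ is a differential indeterminate.

\begin{lemma}\label{lem:target}
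Let $A=\lceil(2+2\varepsilon)B\rceil$. For $r$ large, there is a space $\mathcal P\subset k[T_0,\dots,T_r]$ of dimension at least $\varepsilon B\Lambda/2$, whose elements $Q$ have weight at most $W$ and degree at most $A$, and satisfy the following conditions.
\begin{enumerate}[label=(\alph*)]
\item The expression $z^AQ[1/z]$ is a polynomial in $z$ and its derivatives.
\item For each $i$, all monomials of $Q[\beta_i+z]$ have total degree at least $(1-\varepsilon)B$.
\item For each $i$ and each integer $t\geq m_i$, the exponent of $z$ in every monomial of $Q[\beta_i+z^t]$ is at least $t\gamma_iB$.
\end{enumerate}
\end{lemma}
\begin{proof}
The polynomials of weight at most $W$ form a free $k[T_0]$-module of rank $\Lambda$. Glue two copies by $y=1/z$ to obtain a vector bundle $\mathcal E$ on $\PP^1$. We have $y^{(j)}=-z^{-2}z^{(j)}$ up to terms of higher degree in the derivatives of $z$. So the transition matrix is triangular with diagonal entries $\pm z^{-2|\bb|}$, and $\deg\mathcal E=-2\sum_\bb|\bb|$. The polynomials satisfying (a) form $H^0(\mathcal E(A\infty))$. Substituting back $z=1/y$ shows that they have degree at most $A$. By Riemann--Roch and Lemma \ref{lem:simplex}, for $r$ large this space has dimension at least
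\[\sum_\bb(A+1-2|\bb|)\geq\varepsilon B\Lambda.\]
It remains to show that (b) and (c) impose $o(B\Lambda)$ conditions.

Write $z^lz^\bb$ for $z^l\prod_{j\geq1}(z^{(j)})^{b_j}$. A monomial violating (b) has $|\bb|<(1-\varepsilon)B$ and $l<B$. By Lemma \ref{lem:simplex}, there are $o(B\Lambda)$ such monomials.

Now assume (b). Every monomial $z^lz^\bb$ of $Q[\beta_i+z^t]$ has weight at most $W$, and its total degree $l+|\bb|$ is a multiple of $t$ which is at least $t(1-\varepsilon)B$. If it violates (c), then
\[|\bb|>t(1-\varepsilon-\gamma_i)B\geq t\Bigl(\frac1{m_i}+\varepsilon\Bigr)B\geq(1+t\varepsilon)B.\]
By Lemma \ref{lem:simplex}, there are $o(\Lambda)/t^2$ such $\bb$, uniformly in $t$. For each of them, at most $B+1$ values $l<t\gamma_iB$ satisfy the congruence modulo $t$. Summing over $i$ and $t$ gives $o(B\Lambda)$ conditions.
\end{proof}

Let $(C,S)$ be defined over $k$. Choose a nonconstant $x\in k(C)$ of degree at most $g+1$, and let $\partial=d/dx$.

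\begin{proposition}\label{prop:hidden}
There is an $r_0=r_0(\Delta,\theta)$ with the following property. Let $r\geq r_0$, put $d_0=(g+1)r$, and suppose that $|S|\leq r^\theta d_0$. Then there is a nonzero differential polynomial over $k(C)$, of order at most $4d_0$ and degree at most $3d_0^4$, which vanishes on $\cM(C,S)$.
\end{proposition}
\begin{proof}
Let $\sum_P\lambda_PP$ be the divisor of zeros of $dx$; its degree is at most $4g$. The derivation $\partial$ lowers orders at $P$ by at most $\lambda_P+1$, and it preserves $\cO_{C,P}$ if $\lambda_P=0$. Choose an effective divisor $G$, disjoint from $S$, of degree $\lceil\varepsilon Bd_0\rceil+g$. Then
\begin{equation}\label{eq:dim}
\dim\bigl(\mathcal P\otimes H^0(\cO_C(G))\bigr)\geq\tfrac12\varepsilon^2r^6d_0\Lambda.
\end{equation}

For $P\in S$ with $\lambda_P=0$, choose a uniformizer $\tau$ at $P$. On an element $Q$ of this space we impose the following condition.
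\begin{enumerate}
\item[(d)] For all $i$ and all $t\geq1$, every coefficient of the differential polynomial $Q[\beta_i+\tau^tz]$ has order at least $t\gamma_iB$ at $P$.
\end{enumerate}
Consider a monomial in $z$ and its derivatives of total degree $e$ and weight $w$. By (b), its coefficient is zero unless $e\geq(1-\varepsilon)B$. By the Leibniz rule, its coefficient has order at least $te-(W-w)$. So $\tau^l$ can occur in that coefficient only if $w\leq W-(te-l)$. The monomial is determined by $e$ and $\bb$. By Lemma \ref{lem:simplex}, the number of conditions at $P$ is therefore at most
\begin{align*}
\sum_i\sum_{t\geq1}\ \sum_{e\geq(1-\varepsilon)B}\ \sum_{l<t\gamma_iB}3\Lambda\exp\Bigl(-\frac{te-l}{r^3}\Bigr)
&\leq12r^6\Lambda\sum_i\sum_{t\geq1}\exp\bigl(-t(1-\varepsilon-\gamma_i)H\bigr)\\
&\leq c\,r^{6-\theta-\varepsilon}\Lambda.
\end{align*}
Here we used $1-\varepsilon-\gamma_i\geq\theta+\varepsilon$ and $H\geq\log r$. Since $|S|\leq r^\theta d_0$, comparison with \eqref{eq:dim} shows that, for $r$ large, some nonzero $Q$ satisfies (d) at all these points.

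Let $f\in\cM(C,S)$ have degree $d\geq d_0$, and suppose that $Q[f]\neq0$. We claim that
\begin{equation}\label{eq:div}
\operatorname{div}Q[f]\ \geq\ B\sum_i\gamma_if^*[\beta_i]-Af^*[\infty]-G-2W\sum_P\lambda_PP.
\end{equation}
This is clear where $f$ is finite and different from all $\beta_i$, and it follows from (a) at the poles of $f$. Suppose that $f-\beta_i$ vanishes to order $t\geq1$ at $P$. If $\lambda_P>0$, then $\partial^j(f-\beta_i)$ has order at least $t-2j\lambda_P$, and we apply (b). If $\lambda_P=0$ and $P\in S$, we apply (d). If $\lambda_P=0$ and $P\notin S$, then $t\geq m_i$ and $f=\beta_i+z^t$ for a uniformizer $z$ of the completed local ring, so we apply (c). This proves \eqref{eq:div}.

We have $gW\leq Bd_0/H$. Hence, for $r$ large, $\deg G+8gW\leq2\varepsilon Bd$ and $A\leq(2+3\varepsilon)B$. Taking degrees in \eqref{eq:div} gives $0\geq Bd(\sum_i\gamma_i-2-5\varepsilon)$, which contradicts \eqref{eq:gamma}. Thus $Q[f]=0$ whenever $\deg f\geq d_0$.

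Finally, fix $P_0\in C$ and a basis $v_1,\dots,v_u$ of $H^0(\cO_C((d_0+g)P_0))$; note that $u\leq2d_0$. By Riemann--Roch, every function $y$ of degree less than $d_0$ is a quotient of two elements of this space. So the Wronskian of $v_1,\dots,v_u,yv_1,\dots,yv_u$ vanishes. This Wronskian is a differential polynomial in $y$ of order less than $2u$ and degree $u$. It is nonzero, since it does not vanish on functions of degree greater than $d_0+g$. As $A\leq r^4$ for $r$ large, its product with $Q$ has the required properties.
\end{proof}

\section{Counting solutions of differential equations}

We return to an arbitrary $(Y,\Delta)$. In this section we count dominant maps which satisfy given differential equations in $n$ independent directions.

\begin{setup}\label{setup}
Let $L/k$ be finitely generated of transcendence degree $n$. For $1\leq i\leq n$, let $k\subseteq K_i\subset L_i\subseteq L$ be subfields such that $L/L_i$ is finite and $L_i$ is the function field of a smooth projective geometrically connected curve over $K_i$. Let $C_i$ be the base change of this curve to $\overline{K_i}$. Let $S_i\subset C_i$ be finite, and let $\chi\geq1$ be an upper bound for all $\chi(C_i,S_i)$. Let $\partial_i$ be the $K_i$-derivation $d/dx$ for some $x\in L_i\setminus K_i$, extended to $L$. We assume that $\partial_1,\dots,\partial_n$ form an $L$-basis of $\Der_k(L)$. Finally, let $\cF$ be a finite subset of $\bigcap_iY(L_i)$ which is contained in every $\cM(C_i,S_i)$.
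\end{setup}

The $\partial_i$ need not commute. We also fix a transcendence basis $x_1,\dots,x_n$ of $L/k$, with partial derivatives $\delta_1,\dots,\delta_n$. We abbreviate $\Phi_j(f)=\Phi_j(f;\delta_1,\dots,\delta_n)$, and we use formula \eqref{eq:Phi} for any $f\in L^M$ with $b(f)\neq0$. The next lemma is the rigidity argument of \cite{KO,Tsu,BJ} in the form we need.

\begin{lemma}\label{lem:KO}
Let $V\subset L$ be a finite-dimensional $k$-subspace. There are only finitely many $f\in L^M$ which satisfy the equations of $\widetilde Y$ and have $b(f)\neq0$, $\Phi_0(f)\neq0$ and $\Phi_j(f)\in V$ for all $j$.
\end{lemma}
\begin{proof}
Put $\phi_j=\Phi_j(f)$, so that $f_j=\phi_j/\phi_0$. The tuples $\phi$ obtained in this way form a locally closed subset of $V^{M+1}$. Let $F$ be the function field of one of its components. The generic point of the component gives a point $f$ of $\widetilde Y$ over the fraction field of $L\otimes_kF$, with $\Phi_j(f)\in V\otimes F$. This point is generic because its Jacobian determinant is nonzero.

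Let $v$ be a divisorial valuation of $F/k$, with uniformizer $\pi$. The $\delta_i$, extended $F$-linearly, preserve the discrete valuation ring $(L\otimes\cO_v)_{(\pi)}$ and kill $\pi$. By Lemma \ref{lem:val}, we have $\Phi_j(f)\in V\otimes\cO_v$. As this holds for all $v$, we get $\Phi_j(f)\in V$. So the component is a point.
\end{proof}

The \emph{separant} of a nonconstant polynomial in $T_0,\dots,T_r$ is its derivative with respect to the last variable which occurs in it.

\begin{lemma}\label{lem:prolong}
For $1\leq i\leq n$, let $Q_i\in L[T_0,\dots,T_r]$ be nonconstant of degree at most $E$, with separant $A_i$; we evaluate both using $\partial_i$. For each multi-index $\beta$ with $|\beta|=nr+1$, there is a polynomial $R_\beta$ over $L$ of degree at most $nE$ such that
\[A_1[\psi]\cdots A_n[\psi]\;\delta^\beta\psi=R_\beta\bigl((\delta^{\beta'}\psi)_{|\beta'|\leq nr}\bigr)\]
whenever $\psi\in L$ and $Q_1[\psi]=\dots=Q_n[\psi]=0$. If the $Q_i$ are linear forms, so is $R_\beta$.
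\end{lemma}
\begin{proof}
If $|\gamma|=nr+1$, then $\gamma_i>r$ for some $i$. Let $T_{r_i}$ be the last variable of $Q_i$. Choose a product $\Theta_\gamma=\Theta\,\partial_i^{r_i}$ in which each $\partial_l$ occurs $\gamma_l$ times. Applying the nonempty product $\Theta$ to $Q_i[\psi]=0$ expresses $A_i[\psi]\,\Theta_\gamma\psi$ as a polynomial of degree at most $E$ in the derivatives of order at most $nr$. The symbols of the $\Theta_\gamma$ form a basis of $\Sym^{nr+1}\Der_k(L)$. Hence $\delta^\beta$ is an $L$-linear combination of the $\Theta_\gamma$ and of operators of lower order, and the lemma follows.
\end{proof}

Let $V$ be the $k$-span of the $\Phi_j(f)$ with $f\in\cF$ and $0\leq j\leq M$. Let $P$ be a general closed point of a model of $L$, and let $\fm$ be the maximal ideal of its local ring $\cO_P$. In particular, $V\subset\cO_P$ and the $x_i-x_i(P)$ are local parameters.

\begin{lemma}\label{lem:jets}
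There is an integer $2\leq J\leq(2\chi)^c$ with the following property. Consider the $f\in\cO_P^M$ such that
\begin{enumerate}[label=(\alph*)]
\item $b(f)$ and $\Phi_0(f)$ are units,
\item $f$ satisfies the equations of $\widetilde Y$ modulo $\fm^J$, and
\item $\Phi_j(f)\in V+\fm^J$ for all $j$.
\end{enumerate}
For $P$ general, these $f$ fall into finitely many classes modulo $\fm^J$.
\end{lemma}
\begin{proof}
For each $i$, complete $\partial_i$ to a basis of $\Der_k(L_i)$ consisting of derivations preserving $K_i$. Changing the basis of derivations multiplies all $\Phi_j(f)$ by one element of $L^\times$. So, by Lemma \ref{lem:degree}(a), the $K_i$-span of $V$ has dimension at most $N\chi+1$. Expressing the $\delta_l$ in this basis shows that the $K_i$-span of $V+\sum_l\delta_lV$ has dimension at most $c\chi$.

Let $\phi\in V^{M+1}$ with $\phi_0\neq0$, and put $\tilde f_j=\phi_j/\phi_0$. Consider the values at $\tilde f$ of the equations of $\widetilde Y$, together with the function
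\[b(\tilde f)\phi_0-a(\tilde f)\det(\delta_i\tilde f_l)^N.\]
After multiplication by a fixed power of $\phi_0$, these are polynomials of bounded degree in the $\phi_j$ and $\delta_l\phi_j$. We call them the \emph{test functions} of $\phi$. As $\phi$ varies, they lie in a space whose $K_i$-span has dimension at most some integer $e\leq(2\chi)^c$, for every $i$.

Taking Wronskians, we find for each $i$ a monic linear equation in $\partial_i$, of order at most $e$, satisfied by all test functions. By Lemma \ref{lem:prolong}, their derivatives of order $ne+1$ are fixed linear combinations of their derivatives of lower order. For $P$ general, the coefficients of these combinations are regular at $P$. Then all derivatives of a test function in $\fm^{ne+1}$ vanish at $P$, so such a test function is zero.

Put $J=ne+2$, and let $f$ satisfy (a)--(c). Choose $\phi_j\in V$ congruent to $\Phi_j(f)$ modulo $\fm^J$. Then $\phi_0$ is a unit and $\tilde f\equiv f\bmod\fm^J$. Hence the test functions of $\phi$ lie in $\fm^{J-1}$, and so they vanish. Thus $\tilde f$ belongs to the finite set of Lemma \ref{lem:KO}.
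\end{proof}

\begin{proposition}\label{prop:count}
In Setup \ref{setup}, let $E\geq1$. Suppose that, for $1\leq i\leq n$ and $1\leq j\leq M$, there is a nonzero $Q_{ij}\in L[T_0,\dots,T_r]$ of degree at most $E$ with
\[Q_{ij}(f_j,\partial_if_j,\dots,\partial_i^rf_j)=0\qquad\text{for all }f\in\cF.\]
Then $|\cF|\leq(2\chi E)^{c(r+1)^n}$.
\end{proposition}
\begin{proof}
Taking separants repeatedly turns $Q_{ij}$ into a nonzero constant in at most $E$ steps. For each $f$, some member of this chain vanishes on $f_j$ while its separant does not. After dividing $\cF$ into at most $E^{nM}$ parts, we may therefore assume that the separant of $Q_{ij}$ is nonzero on $f_j$ for all $i,j$ and $f\in\cF$.

Let $w(f)$ be the vector of all $\delta^\beta f_j$ with $1\leq j\leq M$ and $|\beta|\leq nr$. Its length $\rho$ is at most $c(r+1)^n$. Let $A$ be the product of the separants, regarded as a polynomial in $w$. By Lemma \ref{lem:prolong}, there are polynomials $R_{il}$ over $L$ with
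\[\delta_iw_l(f)=R_{il}(w(f))/A(w(f))\qquad\text{for all }f\in\cF,\]
where $A$ and the $R_{il}$ have degree at most $cE$. Let $J$ be as in Lemma \ref{lem:jets}. Differentiating repeatedly, we obtain polynomials $R_{j,\beta}$ over $L$ of degree at most $cJE$ such that
\[\delta^\beta f_j=R_{j,\beta}(w(f))/A(w(f))^{2J}\qquad\text{for all }f\in\cF\text{ and }|\beta|\leq J.\]

Choose $P$ general. Then the coefficients of these polynomials and the entries of the $w(f)$ are regular at $P$. Moreover, $A(w(f))$, $b(f)$ and $\Phi_0(f)$ are units at $P$, and the values $f(P)$ for $f\in\cF$ are distinct. For $\xi\in k^\rho$ with $A(\xi)(P)\neq0$, define $f^\xi\in\cO_P^M$ by
\[f^\xi_j=\sum_{|\beta|\leq J}\frac{R_{j,\beta}(\xi)(P)}{A(\xi)(P)^{2J}}\,\frac{(x-x(P))^\beta}{\beta!}.\]
Let $\Xi$ be the set of these $\xi$ for which $f^\xi$ satisfies (a)--(c) of Lemma \ref{lem:jets}.

Condition (a) is open. Conditions (b) and (c) are linear in the Taylor coefficients of order less than $J$ of fixed rational expressions in $f^\xi$ and its first derivatives. These coefficients are rational functions of $\xi$, with numerators and a common denominator of degree at most $cJ^2E$. Thus $\Xi$ is open in a closed subset of $\bA^\rho$ cut out in degree at most $cJ^2E$. By B\'ezout's inequality, it has at most $(cJ^2E)^\rho$ components.

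By Lemma \ref{lem:jets}, the morphism $\xi\mapsto f^\xi\bmod\fm^J$ has finite image on $\Xi$, so it is constant on each component. For $f\in\cF$ and $\xi=w(f)(P)$, we have $f^\xi\equiv f\bmod\fm^{J+1}$, and hence $\xi\in\Xi$. Distinct elements of $\cF$ therefore give points on distinct components. Since $J\leq(2\chi)^c$, this concludes the proof.
\end{proof}

\section{Counting orbifold maps}

We now prove the theorems of the introduction, starting with the more general form of Theorem \ref{thm1}.

\begin{theorem}\label{thm:final}
Let $X$ be a smooth variety of dimension $n=\dim Y$. For $1\leq i\leq n$, let $\mathcal C_i\to B_i$ be a smooth family of connected curves over a variety of dimension $n-1$, and let $u_i\colon\mathcal C_i\to X$ be a morphism. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item The geometric generic fibre of $\mathcal C_i\to B_i$ is $C_i\setminus S_i$, with $\chi(C_i,S_i)\leq\chi$.
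\item There are closed points $P_i\in\mathcal C_i$ over a common point of $X$ such that $u_i$ is \'etale at $P_i$ and the tangent lines to the fibres at the $P_i$ span the tangent space of $X$.
\end{enumerate}
Then there are at most $c^\chi$ dominant orbifold morphisms $X\to(Y,\Delta)$, where $c=c(Y,\Delta)$.
\end{theorem}
\begin{proof}
Let $\cF$ be a nonempty finite set of such morphisms. Put $K_i=k(B_i)$ and $L_i=k(\mathcal C_i)$. Let $L$ be the function field of the component of $\mathcal C_1\times_X\dots\times_X\mathcal C_n$ through $(P_1,\dots,P_n)$. By (b), the derivations $\partial_i$ along the fibres form a basis of $\Der_k(L)$.

By Remark \ref{rem:restrict}, every $f\in\cF$ lies in $\cM(C_i,S_i)$. It is nonconstant on $C_i$, because $K_i$ has transcendence degree $n-1$. So $\chi(C_i,S_i)\geq1$ by Lemma \ref{lem:degree}, and we are in Setup \ref{setup}.

Proposition \ref{prop:ode} gives equations $Q_{ij}$ of order at most $n$ and degree at most $c^\chi$. Expanding their coefficients in a basis over $L_i$, we may take them over $L_i$. Proposition \ref{prop:count}, with $r=n$ and $E=c^\chi$, now gives $|\cF|\leq c^\chi$ after enlarging $c$.
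\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\cF$ be a nonempty finite set of dominant orbifold near-maps. Remove from $X$ its singular locus and the indeterminacy loci of these maps. These sets have codimension at least two, so the general curve section is unchanged.

If $\dim X>n$, the maps remain dominant, distinct and orbifold on a general hyperplane section. Repeating this, we may assume that $\dim X=n$.

Choose general linear forms $\ell_0,\dots,\ell_n$. Let $\mathcal C_i$ be the family of curve sections
\[X\cap\{\ell_j=t_j\ell_0\text{ for all }j\neq i\},\]
where $(t_j)_{j\neq i}$ runs over a suitable dense open subset of $\bA^{n-1}$. Its members are general curve sections, and $\mathcal C_i\to X$ is birational. At a general point of $X$, the functions $\ell_j/\ell_0$ are \'etale coordinates and these curves are the coordinate curves. Thus Theorem \ref{thm:final} applies with $\chi=\chi(X)$.
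\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
As in the previous proof, we may assume that $X=C\setminus S$ is a curve. Note that $g+1$ and $|S|$ are at most $3\chi$.

If $Y$ has genus at least two, Theorem \ref{thm1} for $C$ and $(Y,0)$ gives the bound $c^{2g-2}$, which suffices. If $Y$ has genus one, choose an origin in $\supp\Delta$. The quotient by $\pm1$ is an orbifold morphism to $\PP^1$ with multiplicities $(2,2,2,4)$, which is of general type, and composition with it is at most two-to-one. So we may assume that $Y=\PP^1$.

Define $\theta\in(0,1/6)$ by $\alpha=1/(1+\theta)$. Let $r$ be the least integer with $r\geq r_0$ and $r\geq(|S|/(g+1))^\alpha$. Then $d_0=(g+1)r$ satisfies
\[|S|\leq r^\theta d_0\qquad\text{and}\qquad d_0\leq c\,(g+1)^{1-\alpha}\chi^\alpha\leq c\chi.\]
By Propositions \ref{prop:hidden} and \ref{prop:count}, every finite subset of $\cM(C,S)$ has at most $(6\chi d_0^4)^{cd_0}$ elements. This is the claimed bound.
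\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that $\dim Y\geq1$ and that $X$ is affine of positive dimension. General complete intersection curves through $P$, of a fixed large degree, are smooth and connected. They sweep out a dense subset of $X$, and their Euler characteristics are bounded. Finitely many distinct maps remain distinct on a general such curve. A map with $f(P)=y$ is generic on this curve. Hence Remark \ref{rem:restrict} and Corollary \ref{cor:pointed} bound the size of every finite set of such maps by the same number.
\end{proof}

\begin{corollary}\label{cor:volume}
Fix a normal projective variety $X\subseteq\PP^\ell$. For a reduced divisor $D\subset X$ of degree $s\geq1$, the number of dominant orbifold near-maps $X\setminus D\dashrightarrow(Y,\Delta)$ is at most $\exp(O(s))$, and at most $\exp(O(s^{7/8}))$ if $\dim Y=1$. In particular, suppose that $X$ is smooth of dimension $n=\dim Y$ and that $D$ is a hypersurface section of large degree with strict normal crossings. Then this number is at most $\exp(O(v^{7/8}))$, where $v=(K_X+D)^n$.
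\end{corollary}
\begin{proof}
We have $g(X\setminus D)=g(X)$ and $\chi(X\setminus D)=\chi(X)+s$. Apply Theorem \ref{thm1}, and Theorem \ref{thm2} with $6/7<\alpha<7/8$. For the last assertion, note that $v$ is comparable to $s^n$.
\end{proof}

We do not know whether the bound $\exp(O(s))$ can be replaced by $\exp(o(s))$ for every $(Y,\Delta)$ of dimension at least two.

\begin{thebibliography}{BCPZZ26}

\bibitem[BD97]{BD} T.~Bandman and G.~Dethloff, \emph{Estimates of the number of rational mappings from a fixed variety to varieties of general type}, Ann. Inst. Fourier \textbf{47} (1997), 801--824.

\bibitem[BJ23]{BJ} F.~Bartsch and A.~Javanpeykar, \emph{Kobayashi--Ochiai's finiteness theorem for orbifold pairs of general type}, arXiv:2306.09123.

\bibitem[BJR23]{BJR23} F.~Bartsch, A.~Javanpeykar and E.~Rousseau, \emph{Weakly-special threefolds and non-density of rational points}, arXiv:2310.09065.

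\bibitem[BJR26]{BJR26} F.~Bartsch, A.~Javanpeykar and E.~Rousseau, \emph{The theorem of Maehara--Severi for maps of general type}, arXiv:2602.02314.

\bibitem[BCPZZ26]{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang and K.~Z.~Zheng, \emph{Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

\bibitem[Bui93]{Bui} A.~Buium, \emph{Effective bound for the geometric Lang conjecture}, Duke Math. J. \textbf{71} (1993).

\bibitem[Cam11]{Cam} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011).

\bibitem[Dem11]{Dem} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011).

\bibitem[Eve86]{Eve} J.-H.~Evertse, \emph{On equations in two $S$-units over function fields of characteristic $0$}, Acta Arith. \textbf{47} (1986).

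\bibitem[Hei05]{Heier} G.~Heier, \emph{Effective finiteness theorems for maps between canonically polarized compact complex manifolds}, Math. Nachr. \textbf{278} (2005).

\bibitem[Hei83]{Heintz} J.~Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983).

\bibitem[HS80]{HS} J.~Heintz and C.-P.~Schnorr, \emph{Testing polynomials which are easy to compute}, Proc. 12th ACM Symposium on Theory of Computing, 1980.

\bibitem[HP00]{HP} E.~Hrushovski and A.~Pillay, \emph{Effective bounds for the number of transcendental points on subvarieties of semi-abelian varieties}, Amer. J. Math. \textbf{122} (2000).

\bibitem[JLSZ23]{JLSZ} A.~Javanpeykar, S.~Lu, R.~Sun and K.~Zuo, \emph{Finiteness of pointed maps to moduli spaces of polarized varieties}, arXiv:2310.06784.

\bibitem[Jer26]{Jer} F.~G.~Jeronimo, \emph{Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes}, arXiv:2609.05870.

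\bibitem[KO75]{KO} S.~Kobayashi and T.~Ochiai, \emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. \textbf{31} (1975).

\bibitem[Kop15]{Kop} S.~Kopparty, \emph{List-decoding multiplicity codes}, Theory Comput. \textbf{11} (2015).

\bibitem[Mor79]{Mori} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979).

\bibitem[NP07]{NP} J.~C.~Naranjo and G.~P.~Pirola, \emph{Bounds of the number of rational maps between varieties of general type}, Amer. J. Math. \textbf{129} (2007).

\bibitem[Tan99]{Tan} M.~Tanabe, \emph{A bound for the theorem of de Franchis}, Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem[Tan26]{Tan26} M.~Tanabe, \emph{Improved bounds on the number of holomorphic maps between compact Riemann surfaces}, arXiv:2605.21137.

\bibitem[Tsu79]{Tsu} R.~Tsushima, \emph{Rational maps to varieties of hyperbolic type}, Proc. Japan Acad. Ser. A \textbf{55} (1979).

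\end{thebibliography}

\end{document}
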